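\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A nearly exponential lower bound\\ for the grid Ramsey problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The grid Ramsey number $G(r)$ is the least $N$ for which every $r$-colouring of the edges of the Cartesian product $K_N\times K_N$ contains a rectangle whose two horizontal edges have equal colours and whose two vertical edges have equal colours. Shelah's upper bound on $G(r)$ has the form $2^{r^{2+o(1)}}$, while the lower bound of Conlon, Fox, Lee and Sudakov is quasipolynomial. We prove that $G(r)\geq 2^{r^{1-o(1)}}$. The colouring comes from a random recursive partition of the grid, which we examine at several scales.
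\end{abstract}

\section{Introduction}

The graph $K_N\times K_N$ has vertex set $[N]^2$. We regard $(x,y)$ as lying in column $x$ and row $y$, and two vertices are adjacent when they share a row or a column. Two columns $x,x'$ and two rows $y,y'$ form an \emph{alternating rectangle} in an edge-colouring $\chi$ if
\[\chi\big((x,y)(x',y)\big)=\chi\big((x,y')(x',y')\big)\quad\text{and}\quad\chi\big((x,y)(x,y')\big)=\chi\big((x',y)(x',y')\big).\]
The grid Ramsey problem asks for the growth of $G(r)$, the least $N$ such that every $r$-edge-colouring of $K_N\times K_N$ has an alternating rectangle. This is the first non-trivial case of the cube lemma, with which Shelah~\cite{Shelah} obtained primitive recursive bounds for the Hales--Jewett theorem. A much more efficient cube lemma would improve those bounds, and this led Graham, Rothschild and Spencer~\cite{GRS} to ask whether $G(r)$ grows polynomially.

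Two applications of the pigeonhole principle give Shelah's bound $G(r)\leq r^{\binom{r+1}{2}}+1$. It was improved by Gy\'arf\'as~\cite{Gyarfas}, by Corsten~\cite{Corsten} and by Mili\'cevi\'c~\cite{Milicevic}, who used quasirandomness to obtain
\[G(r)\leq\Big(1-\frac{1-o(1)}{128r^2}\Big)r^{\binom{r+1}{2}}.\]
In the other direction, Heinrich~\cite{Heinrich} and Faudree, Gy\'arf\'as and Sz\H{o}nyi~\cite{FGS} showed that $G(r)=\Omega(r^3)$. Conlon, Fox, Lee and Sudakov~\cite{CFLS} then ruled out polynomial growth by proving
\[G(r)\geq 2^{\Omega\big((\log r)^{5/2}/\sqrt{\log\log r}\big)}.\]
(All logarithms in this paper are to base 2.) These results leave open whether the exponential in Shelah's bound is needed, or whether $G(r)$ is merely quasipolynomial. We show that $G(r)$ grows at least nearly exponentially.

\begin{theorem}\label{mainThm}
For all sufficiently large $r$,
\[G(r)>2^{r^{1-\varepsilon(r)}},\qquad\text{where}\quad\varepsilon(r)=40(\log r)^{-1/4}.\]
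\end{theorem}

Together with Shelah's bound, this gives
\[r^{1-o(1)}\leq\log G(r)\leq r^{2+o(1)},\]
so $\log\log G(r)$ is determined up to a factor of $2+o(1)$. We do not decide where between 1 and 2 the true exponent lies.

In terms of the least number $g(N)$ of colours needed to avoid alternating rectangles in $K_N\times K_N$, Theorem~\ref{mainThm} says that $g(N)\leq(\log N)^{1+o(1)}$. This has a consequence for hypergraphs. Let $f_3(n,4,3)$ be the least number of colours in a colouring of the triples of $[n]$ in which any four points span at least three colours. It is shown in~\cite{CFLS} that $f_3(2n,4,3)\leq2\lceil\log n\rceil^2g(n)$, and hence $f_3(n,4,3)\leq(\log n)^{3+o(1)}$.

Our proof builds on two earlier ideas. The first is to colour a pair of words according to the first place where they differ, as in the colourings of Mubayi~\cite{Mubayi} and of~\cite{CFLS}. The second, from~\cite{CFLS}, is to give random colours to the edges in one direction, and then to colour the other direction by properly colouring the resulting graphs of agreements. Here the words are attached to the vertices of the grid rather than to its rows and columns, and each direction plays both roles at once. For the probabilistic estimates we use the disjointness argument of Erd\H{o}s and Tetali~\cite{ET}. The proof is self-contained.

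\section{Proof of Theorem~\ref{mainThm}}

\subsection{Overview of the argument}

Let $P$ be a pair of columns or a pair of rows. The \emph{edges of $P$} are the $N$ edges joining its two members. Opposite sides of a rectangle are edges of the same pair, so the colours may be named separately for each $P$.

We begin by splitting the rows and the columns at random into two classes each, and repeating this independently in each of the four resulting subgrids. After $D=4\log N$ rounds, every vertex has acquired a word of length $D$. The subgrids that meet both members of a given pair $P$ are controlled by a critical branching process, so there are only $O(D^3)$ of them. We could now avoid alternating rectangles by colouring each edge with the longest common prefix of the words at its ends, together with one more letter. Our task is to achieve the same effect with only $D^{1+o(1)}$ colours.

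To do this, we locate the end of the common prefix in $s$ stages, each of which narrows its position by a factor of $B=D^{1/s}$. The record of this search is the \emph{transcript} of the edge. Every edge also carries a short random \emph{tag}. If the vertical sides of a rectangle have equal tags, then certain bits in the transcripts of its horizontal sides become \emph{marked}, and vice versa. Essentially, we only need to distinguish transcripts whose first difference is at a marked bit.

Marked bits are rare for a typical pair $P$. However, there are exponentially many pairs in terms of $D$, so we must allow each of them about $D$ unlikely coincidences. The main point is to make the costs of these coincidences add rather than multiply. For this purpose the rows and columns receive random labels at each stage, and an edge goes on to the next stage only if its ends have equal labels. All later random choices are made independently for different values of these labels, and the labels become longer from one stage to the next. As a result, each coincidence affects only a few places in the tree of transcripts. We can then colour an edge by the last such place on its transcript and the few marked bits that follow it.

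\subsection{Proof}

Let $\Sigma=\{0,1\}^2$, and write $|u|$ for the length of a word $u$. Given a map $z\colon[N]^2\to\Sigma^D$ and a pair $P$ of columns or of rows, let $T_P$ be the set of all words, including the empty one, that are a common prefix of $z(w)$ and $z(w')$ for some edge $ww'$ of $P$.

\begin{lemma}\label{words}
Let $D\geq16$ be a multiple of $4$ and let $N=2^{D/4}$. There is a map $z\colon[N]^2\to\Sigma^D$ such that adjacent vertices receive distinct words and $|T_P|\leq2D^3$ for every pair $P$ of columns or of rows.
\end{lemma}

\begin{proof}
For every word $u$ over $\Sigma$ with $|u|<D$, choose functions $\phi_u,\psi_u\colon[N]\to\{0,1\}$ uniformly and independently at random. Build $z(x,y)$ letter by letter: if the part constructed so far is $u$, the next letter is $(\phi_u(x),\psi_u(y))$. As long as the words of two adjacent vertices agree, their next letters agree with conditional probability $1/2$. There are fewer than $N^3$ edges, so the probability that some edge has equal words at its ends is at most $N^32^{-D}=2^{-D/4}$.

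Now let $P=\{x,x'\}$ be a pair of columns. Form a tree of words, rooted at the empty word, in which a word $u$ with $|u|<D$ has no children if $\phi_u(x)\neq\phi_u(x')$, and otherwise has two children, obtained by appending the letters $(\phi_u(x),0)$ and $(\phi_u(x),1)$. This tree contains $T_P$. Its generation sizes $Z_0,Z_1,\dots,Z_D$ form a branching process with offspring generating function $F(t)=(1+t^2)/2$. For $n\geq2$ we have
\[F\Big(1+\frac1n\Big)=1+\frac1n+\frac1{2n^2}\leq1+\frac1{n-1}.\]
The generating function of $Z_d$ is the $d$-fold iterate of $F$. Therefore, for $d<D$,
\[\mathbb E\Big(1+\frac1{2D}\Big)^{Z_d}\leq1+\frac1{2D-d}\leq2.\]
Since $(1+\frac1{2D})^{2D}\geq2$, Markov's inequality gives $\mathbb P(Z_d\geq2D^2)\leq2^{1-D}$. The same estimate holds for pairs of rows, and there are fewer than $N^2=2^{D/2}$ pairs in total. As
\[2^{-D/4}+2^{D/2}\cdot D\cdot2^{1-D}<1,\]
there is an outcome in which adjacent vertices have distinct words and $Z_d<2D^2$ for all pairs and all $d<D$. In this outcome every word of $T_P$ has length less than $D$, so $|T_P|\leq2D^3$.
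\end{proof}

The next lemma is a form of the disjointness lemma of Erd\H{o}s and Tetali~\cite{ET}.

\begin{lemma}\label{hitting}
Let $h,D$ be positive integers and let $(\xi_\omega)_{\omega\in\Omega}$ be independent random variables. Consider finitely many events whose probabilities sum to at most $1$. Suppose that each event is determined by the variables indexed by a specified non-empty set of at most $h$ elements of $\Omega$, called its support. Then, with probability at least $1-1/D!$, some set of at most $hD$ elements of $\Omega$ meets the support of every event that occurs.
\end{lemma}

\begin{proof}
Events with pairwise disjoint supports are independent. Hence, if $\mu\leq1$ is the sum of the probabilities, the expected number of families of $D$ occurring events with pairwise disjoint supports is at most $\mu^D/D!\leq1/D!$. If there is no such family, take a maximal family of occurring events with pairwise disjoint supports. The union of their supports is the required set.
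\end{proof}

From now on, $s$ is a sufficiently large integer, and
\[D=2^{s^4},\qquad N=2^{D/4},\qquad B=2^{s^3},\qquad q=2^{s^2},\qquad m=6s^5.\]
For $0\leq k\leq s$, put
\[\ell_k=B^{s-k}\qquad\text{and}\qquad m_k=5(k+1)s^4.\]
Thus $\ell_0=D$, $\ell_s=1$ and $2s^3\leq m_k\leq m$. We fix a map $z$ given by Lemma~\ref{words}.

\medskip
\noindent\textbf{Contexts.} Our random choices are indexed by \emph{contexts}, each of which has a \emph{level} and a \emph{word}. There is one context of level 0, called the root, and its word is empty. For $1\leq k\leq s$, a context of level $k$ is a quadruple $(c,a,b,u)$, where $c$ is a context of level $k-1$, $a,b\in\{0,1\}^{m_{k-1}}$, and $u$ is obtained from the word of $c$ by appending $p\ell_k$ letters of $\Sigma$, for some integer $0\leq p<B$. The word of this context is $u$, and its \emph{stem} is $(c,a,b)$.

For every context $c$, of level $k$ say, we choose functions
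\[\alpha_c,\beta_c\colon[N]\to\{0,1\}^{m_k}\qquad\text{and}\qquad\eta_c\colon\bigcup_{d\leq D}\Sigma^d\to\{0,1\}^m.\]
A \emph{key} is a triple $\kappa=(c,\theta,v)$, where $c$ is a context, $\theta\in\{1,2\}$ and $v$ is a binary string of length less than $m$. For every key $\kappa$ we choose functions
\[\rho_\kappa,\sigma_\kappa\colon[N]\to[q].\]
All values of all these functions are uniformly random and independent. The functions $\alpha$ and $\rho$ will be evaluated at columns, and $\beta$ and $\sigma$ at rows. The \emph{label} of a vertex $(x,y)$ in the context $c$ is $(\alpha_c(x),\beta_c(y))$.

For an edge $e$, let $d(e)<D$ be the length of the longest common prefix of the words at its ends. For $0\leq k\leq s$, let $u_k(e)$ be their common prefix of length $\ell_k\lfloor d(e)/\ell_k\rfloor$. We attach to $e$ a sequence of contexts $c_0(e),\dots,c_{\lambda(e)}(e)$, where $c_0(e)$ is the root. If $k<s$ and both ends of $e$ have the same label $(a,b)$ in $c_k(e)$, we set
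\[c_{k+1}(e)=\big(c_k(e),a,b,u_{k+1}(e)\big).\]
Otherwise the sequence stops, and $\lambda(e)=k$.

\medskip
\noindent\textbf{Transcripts.} Fix a pair of columns $P=\{x,x'\}$. A context $c$ is \emph{active} for $P$ if $\alpha_c(x)=\alpha_c(x')$, and \emph{weakly active} for $P$ if these two strings agree in their first $2s^3$ bits.

The \emph{transcript} of an edge $e=(x,y)(x',y)$ of $P$ is a sequence each of whose entries is either a bit or a word over $\Sigma$. It is written in stages $k=0,1,\dots,\lambda(e)$. Stage 0 consists of part (c) below, and each later stage consists of parts (a), (b) and (c), in this order.
\begin{itemize}
\item[(a)] Write, using exactly $s^3$ bits, the integer $0\leq p<B$ for which $|u_k(e)|=|u_{k-1}(e)|+p\ell_k$. We call $p$ the \emph{index} of the stage.
\item[(b)] For $0\leq i\leq p$, let $f_i$ be the prefix of $u_k(e)$ of length $|u_{k-1}(e)|+i\ell_k$. For $i=0,\dots,p-1$ in turn, let $c$ be the context that has the same stem as $c_k(e)$ and has word $f_i$. Write the $m$ bits of $\eta_c(f_{i+1})$, followed by the word $f_{i+1}$ as a single entry. These $m+1$ entries are the \emph{block of $c$}.
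\item[(c)] Write the $m_k$ bits of $\beta_{c_k(e)}(y)$.
\end{itemize}

The bits in part (a) and the first $2s^3$ bits in part (c) are called \emph{compulsory}. Certain other bits are called \emph{tested}, and are given keys, as follows.
\begin{itemize}
\item Each remaining bit in part (c) is tested. Its key is $(c_k(e),1,v)$, where $v$ is the part of $\beta_{c_k(e)}(y)$ that precedes it.
\item Each bit in the block of a context $c$ that is weakly active for $P$ is tested. Its key is $(c,2,v)$, where $v$ is the part of the block that precedes it.
\end{itemize}
A bit is \emph{marked} if it is compulsory, or if it is tested and its key $\kappa$ satisfies $\rho_\kappa(x)=\rho_\kappa(x')$.

For a pair of rows we make the same definitions with rows and columns interchanged, $\alpha$ and $\beta$ interchanged, and $\sigma$ in place of $\rho$.

With $P$ and the random functions fixed, transcripts have the following properties.
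\begin{itemize}
\item[(T1)] An initial segment of a transcript determines whether the next entry is a bit or a word, which part and which block it belongs to, its key if it has one, and whether it is marked. Distinct tested bits of one transcript have distinct keys.
\item[(T2)] The segment that precedes part (c) of stage $k$ is determined by $c_k(e)$.
\item[(T3)] The segment that precedes the block of a context $c$ is determined by $c$ and the index of the stage containing that block. In particular, there are at most $B$ possibilities for this segment when $c$ is given.
\end{itemize}
For (T1), note that the contexts can be recovered while reading the transcript from left to right, and that the blocks of a transcript belong to distinct contexts. For (T2) and (T3), note that a context of level $k$ records the contexts and labels of all earlier stages, and that all word entries in the segment in question are prefixes of its word.

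We say that two edges of $P$ \emph{conflict} if there is a position at which their transcripts have different entries, and the first such position holds a word or a marked bit. By (T1), it does not matter in which of the two transcripts this is checked. The following proposition is the main step of the proof.

\begin{proposition}\label{fewColours}
Let $P$ be a pair of columns or of rows. With probability at least $1-(2s+3)/D!$, the edges of $P$ have a colouring with at most $2^{31s^3}D$ colours in which conflicting edges receive different colours.
\end{proposition}

\begin{proof}
By symmetry, we may assume that $P=\{x,x'\}$ is a pair of columns. In this proof, all transcripts are those of edges of $P$. In four steps, we shall declare certain initial segments of transcripts to be \emph{anchors}. At the start, the only anchor is the empty segment. At any time, the \emph{tail} of a transcript is what remains after deleting its longest initial segment that is an anchor. Adding anchors can only shorten tails. Our aim is to use at most $B^2D$ anchors and to leave at most $29s^3$ marked bits in every tail.

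We shall apply Lemma~\ref{hitting} a total of $2s+3$ times. Each application is conditional on random functions revealed earlier, and has conditional failure probability at most $1/D!$. We describe the construction when all of them succeed. Put
\[h_1=6s^2\qquad\text{and}\qquad h_2=24s^3.\]

\noindent\textbf{Step 1: active contexts.} Let $\mathcal C_0$ consist of the root. For $k<s$, let $\mathcal C_{k+1}$ be the set of all contexts $(c,\alpha_c(x),b,u)$ such that $c\in\mathcal C_k$ is active for $P$ and $u\in T_P$. Every context used in writing a transcript belongs to $\mathcal C=\mathcal C_0\cup\dots\cup\mathcal C_s$. The set $\mathcal C_k$ depends only on the functions $\alpha_c$ with $c$ of level less than $k$.

We reveal the functions $\alpha_c$ level by level, and show that $|\mathcal C_k|\leq2^{m_k}$ and that at most $D$ members of $\mathcal C_k$ are active. The first assertion holds for $k=0$. Suppose that it holds for $k$, and condition on the levels below $k$. Each member of $\mathcal C_k$ is active with probability $2^{-m_k}$, so Lemma~\ref{hitting}, applied to the variables $\alpha_c$ with $h=1$, gives the second assertion. If $k<s$, it follows that
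\[|\mathcal C_{k+1}|\leq D\cdot2^{m_k}\cdot2D^3\leq2^{m_k}D^5=2^{m_{k+1}}.\]
This uses $s+1$ applications of the lemma. For later use, we record that
\begin{equation}\label{contextCount}
|\mathcal C|\,|T_P|^2\leq2^{m_s+1}\cdot4D^6\leq2^m.
\end{equation}

Whenever $c_k(e)$ is active, we make the segment preceding part (c) of stage $k$ an anchor. By (T2), this creates at most $(s+1)D$ anchors. If $\lambda(e)\geq1$, then $c_{\lambda(e)-1}(e)$ is active. Hence every tail now lies within the last stage together with part (c) of the previous stage, if there is one. In particular, every tail has at most $5s^3$ compulsory bits.

\medskip
\noindent\textbf{Step 2: weakly active contexts.} For $1\leq k\leq s$, a \emph{chain} in $\mathcal C_k$ is a set of $h_1$ members of $\mathcal C_k$ that have the same stem and whose words are totally ordered by the prefix relation. A chain is determined by its member with the longest word and the lengths of the other words. So there are at most $|\mathcal C_k|B^{h_1}$ chains.

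As in Step 1, condition only on the levels below $k$. The members of $\mathcal C_k$ are then weakly active independently, each with probability $B^{-2}$. The expected number of chains consisting of weakly active contexts is at most
\[|\mathcal C_k|B^{-h_1}\leq2^mB^{-h_1}=1.\]
By Lemma~\ref{hitting}, all such chains meet some set $\mathcal R_k\subseteq\mathcal C_k$ of size at most $h_1D$. This uses $s$ further applications of the lemma. We make an anchor of every segment that precedes the block of a context in $\mathcal R_1\cup\dots\cup\mathcal R_s$. By (T3), this creates at most $sh_1BD$ anchors.

The blocks that meet a given tail all lie in one stage, say stage $k$. Apart from possibly the first of them, their contexts are outside $\mathcal R_k$, since otherwise the transcript would begin with a longer anchor. These contexts have the same stem and nested words, so at most $h_1-1$ of those outside $\mathcal R_k$ are weakly active. Thus a tail meets at most $h_1$ blocks of weakly active contexts, and at most two parts of type (c). Consequently,
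\begin{equation}\label{testedCount}
\text{every tail has at most $(h_1+2)m$ tested bits.}
\end{equation}

\noindent\textbf{Step 3: collisions.} Condition on all the functions $\alpha_c$ and $\beta_c$. Consider the events $\eta_c(f)=\eta_c(f')$, where $c\in\mathcal C$ and $f,f'$ are distinct words of $T_P$. By~\eqref{contextCount}, their probabilities sum to at most 1. Lemma~\ref{hitting}, applied to the variables $\eta_c(f)$ with $h=2$, gives a set $\mathcal H$ of at most $2D$ pairs $(c,f)$ with the following property:
\begin{equation}\label{collision}
\begin{gathered}
\text{if $c\in\mathcal C$, and $f,f'\in T_P$ are distinct with $\eta_c(f)=\eta_c(f')$,}\\
\text{then $(c,f)\in\mathcal H$ or $(c,f')\in\mathcal H$.}
\end{gathered}
\end{equation}
For each $(c,f)\in\mathcal H$, we make an anchor of every initial segment that ends with the entry $f$ in a block of $c$. By (T3), this creates at most $2BD$ anchors.

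\medskip
\noindent\textbf{Step 4: marked bits.} Condition also on all the functions $\eta_c$. The transcripts, their present tails, the tested bits and their keys are now determined, and the functions $\rho_\kappa$ have not been used. By (T2), a transcript is determined by its last context and its last part (c). So there are at most $|\mathcal C|2^m\leq2^{2m}$ distinct transcripts.

For each distinct transcript and each set of $h_2$ tested bits in its tail, consider the event that all these bits are marked. The $h_2$ keys involved are distinct, so this event has probability $q^{-h_2}$. Since $s$ is large, $(h_1+2)m\leq\sqrt q$. By~\eqref{testedCount}, the probabilities of all these events sum to at most
\[2^{2m}\Big(\frac{(h_1+2)m}{q}\Big)^{h_2}\leq2^{12s^5}q^{-12s^3}=1.\]
Lemma~\ref{hitting}, applied to the variables $\rho_\kappa$, gives a set $\mathcal K$ of at most $h_2D$ keys that meets the support of every event that occurs. We make an anchor of every initial segment that ends with a tested bit whose key lies in $\mathcal K$. By (T2) and (T3), this creates at most $2h_2BD$ anchors.

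Each new tail is contained in the old one and has no bit with key in $\mathcal K$. It therefore has fewer than $h_2$ marked tested bits, and so at most $h_2+5s^3=29s^3$ marked bits altogether. The total number of anchors is at most
\[1+(s+1)D+(sh_1+2+2h_2)BD\leq B^2D.\]

We can now define the colouring. The colour of an edge consists of the longest anchor with which its transcript begins, and the list of the values of the marked bits in its tail, in order, padded with zeros at the end to length $29s^3$. There are at most $B^2D\cdot2^{29s^3}=2^{31s^3}D$ colours.

Suppose that two conflicting edges receive the same colour. They have the same longest anchor, so the first difference between their transcripts lies in their tails. If it is a marked bit, then by (T1) it occupies the same place in both lists, and the lists differ, which is a contradiction. Otherwise, the two transcripts have distinct words $f,f'\in T_P$ at the end of a block of the same context $c\in\mathcal C$. The preceding $m$ bits agree, so $\eta_c(f)=\eta_c(f')$. By~\eqref{collision}, in one of the two transcripts the initial segment ending at this position is an anchor. This is again a contradiction, since the position lies in the tail.
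\end{proof}

It remains to combine these colourings with the tags.

\begin{proof}[Proof of Theorem~\ref{mainThm}]
There are fewer than $2^{D/2}$ pairs of columns or of rows, and $2^{D/2}(2s+3)<D!$. We may therefore fix all the random functions so that the conclusion of Proposition~\ref{fewColours} holds for every pair. For an edge $e$, let $\gamma(e)$ be its colour in the colouring obtained for its pair.

Let $e=(x,y)(x',y)$ be a horizontal edge, with $x<x'$. Its \emph{tag} is the tuple $(t_*,t_0,t_1,\dots,t_s)\in\Sigma\times[q]^{s+1}$ defined as follows.
\begin{itemize}
\item The entry $t_*$ is the letter of $z(x,y)$ in position $d(e)+1$.
\item Let $c=c_{\lambda(e)}(e)$. If $\alpha_c(x)\neq\alpha_c(x')$, and $v$ is the longest common prefix of these two strings, then $t_0=\sigma_{(c,1,v)}(y)$.
\item For $1\leq k\leq\lambda(e)$, let $c=c_k(e)$, and let $f$ and $f'$ be the prefixes of $z(x,y)$ and $z(x',y)$ of length $|u_k(e)|+\ell_k$. If $\eta_c(f)\neq\eta_c(f')$, and $v$ is the longest common prefix of these two strings, then $t_k=\sigma_{(c,2,v)}(y)$.
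\end{itemize}
All entries not specified by these rules are equal to 1. Tags of vertical edges are defined symmetrically, with $\beta$ in place of $\alpha$ and $\rho$ in place of $\sigma$. Let $\chi(e)$ consist of $\gamma(e)$ and the tag of $e$. On the edges of any one pair, $\chi$ takes at most
\[2^{31s^3}D\cdot4q^{s+1}\leq2^{s^4+33s^3}\]
values. By numbering these values separately for each pair, we may regard $\chi$ as a colouring with at most $2^{s^4+33s^3}$ colours.

Suppose that columns $x<x'$ and rows $y<y'$ form an alternating rectangle. Then its two horizontal sides have equal tags and do not conflict, and the same is true of its two vertical sides. We prove by induction on $k=0,\dots,s$ that all four sides $e$ satisfy $\lambda(e)\geq k$ and have the same context $c_k(e)$. This is clear for $k=0$. Suppose that it holds for some $k<s$, and let $c$ be the common context.

We first show that the four corners have the same label in $c$. Suppose that $\alpha_c(x)\neq\alpha_c(x')$, and let $v$ be the longest common prefix of these strings. Then both horizontal sides have $\lambda=k$, and the equality of the entries $t_0$ of their tags gives
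\[\sigma_{(c,1,v)}(y)=\sigma_{(c,1,v)}(y').\]
By (T2), the transcripts of the vertical sides agree before part (c) of stage $k$. They continue with $\alpha_c(x)$ and $\alpha_c(x')$ respectively. So they first differ at a bit that is either compulsory or tested with key $(c,1,v)$. In both cases the bit is marked, and the vertical sides conflict, which is a contradiction. Hence $\alpha_c(x)=\alpha_c(x')$, and by symmetry $\beta_c(y)=\beta_c(y')$. Write $(a,b)$ for the common label.

It follows that all four sides have $\lambda\geq k+1$, and that their contexts of level $k+1$ have the stem $(c,a,b)$. The transcripts of opposite sides agree up to the end of stage $k$. The bits of the next index are compulsory, so the two horizontal sides have the same index $p$ in stage $k+1$, and the two vertical sides have the same index $p'$.

We claim that $p=p'$. If not, we may assume by symmetry that $p<p'$. Let $n$ be the length of the word of $c$. The words of all four corners have a common prefix $u$ of length $n+p\ell_{k+1}$, and both horizontal sides have the context
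\[c^*=(c,a,b,u)\]
at level $k+1$. By (T2), their transcripts agree before part (c) of stage $k+1$, where they continue with $\beta_{c^*}(y)$ and $\beta_{c^*}(y')$. The first $2s^3$ bits of these strings are compulsory, so they agree. In other words, $c^*$ is weakly active for the pair of rows $\{y,y'\}$.

Since $p'>p$, the words $z(x,y)$ and $z(x,y')$ have a common prefix $f$ of length $|u|+\ell_{k+1}$, and the words $z(x',y)$ and $z(x',y')$ have a common prefix $f'$ of the same length. As the horizontal sides have index $p$, we have $f\neq f'$. The transcripts of both vertical sides contain a block of $c^*$, and by (T3) they agree before it. In one of them this block consists of $\eta_{c^*}(f)$ and $f$, and in the other of $\eta_{c^*}(f')$ and $f'$.

\medskip
\noindent\textbf{Case 1: $\eta_{c^*}(f)=\eta_{c^*}(f')$.} The two transcripts first differ at a word, so the vertical sides conflict.

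\medskip
\noindent\textbf{Case 2: $\eta_{c^*}(f)\neq\eta_{c^*}(f')$.} Let $v$ be the longest common prefix of these strings. The entries $t_{k+1}$ in the tags of both horizontal sides are computed from $c^*$, $f$ and $f'$, and their equality gives
\[\sigma_{(c^*,2,v)}(y)=\sigma_{(c^*,2,v)}(y').\]
As $c^*$ is weakly active for $\{y,y'\}$, the transcripts of the vertical sides first differ at a tested bit with key $(c^*,2,v)$. This bit is marked, so the vertical sides conflict.

\medskip
Both cases are impossible, so $p=p'$. Hence $u_{k+1}(e)$ has the same length for all four sides. Since consecutive sides share a corner, these four words are equal. This completes the induction.

Taking $k=s$ and recalling that $\ell_s=1$, we find that $d(e)=|u_s(e)|$ has the same value $d$ for all four sides. The entries $t_*$ in the tags of the horizontal sides are then the letters of $z(x,y)$ and $z(x,y')$ in position $d+1$. These letters differ, because the vertical side $e=(x,y)(x,y')$ has $d(e)=d$. This contradicts the equality of the tags, so $\chi$ has no alternating rectangle.

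Finally, given a large $r$, let $s$ be the largest integer with $s^4+33s^3\leq\log r$. The colouring $\chi$ uses at most $r$ colours, so $G(r)>N=2^{D/4}$. By the maximality of $s$,
\[\log r<(s+1)^4+33(s+1)^3\leq s^4+40s^3-2.\]
As $s\leq(\log r)^{1/4}$, we conclude that
\[\log G(r)>2^{s^4-2}\geq r\cdot2^{-40s^3}\geq r^{1-40(\log r)^{-1/4}}.\qedhere\]
\end{proof}

\end{document}
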